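\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{enumitem}
\setlist{leftmargin=*}

\def\E{\mathbb{E}}
\def\reals{\mathbb{R}}
\def\F{\mathbb{F}}
\def\K{\mathcal{K}}
\def\Pol{\mathcal{P}}
\def\vol{\textnormal{vol}}
\def\cost{\textnormal{cost}}
\def\acc{\textnormal{acc}}
\def\dist{\textnormal{dist}}
\def\KL{\textnormal{KL}}
\def\alg{\textnormal{\sc DeterministicAnnealing}}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\title{Deterministic Volume Approximation:\\ Simulated Annealing as a Convex Program}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper asks how well the volume of an explicitly given polytope in $\reals^n$ can be approximated without randomness. We show that a run of simulated annealing can be replaced by a single semidefinite program of quasi-polynomial size. The result is a deterministic $e^{\epsilon n}$-approximation in time $\exp(O(\epsilon^{-3/2}\log^{10}(m/\epsilon)))$, times a polynomial in the input length, for any polytope with $m$ facets and any projection of one. Earlier deterministic algorithms needed exponential time even for a factor $2^{O(n)}$. We also show that, for projections of polytopes, this is essentially the end of what is possible short of derandomizing all of computation. For any fixed $\kappa\in(0,1)$, a factor $\exp(n^{1-\kappa})$ is achievable in deterministic quasi-polynomial time \emph{if and only if} promise-$\mathsf{BPP}$ is. For polytopes given by their vertices, the same factor would derandomize all circuits of polylogarithmic depth.
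\end{abstract}

\section{Introduction}

Computing volumes is the standard example of what randomness can do for algorithms. Exact computation is $\#\mathsf P$-hard for a polytope given by its facets or by its vertices \cite{DF}. Yet Dyer, Frieze and Kannan \cite{DFK} approximate the volume of any convex body within $1+\epsilon$ in randomized polynomial time, and simulated annealing has since made such algorithms much faster \cite{LV,CV}.

When the body is hidden behind an oracle, the randomness cannot be removed: a deterministic algorithm needs exponentially many queries to get within a factor $C^n$, whatever the constant $C$ \cite{Elekes,BF}. Dadush and Vempala \cite{DV} essentially matched these bounds with a $(1+\epsilon)^n$-approximation in time $(1/\epsilon)^{O(n)}$ for symmetric bodies.

The oracle bounds say nothing about a polytope that is written down in the input, and the power of deterministic algorithms in that case is a long-standing open problem. Reading the description has so far helped little. Ellipsoidal rounding gives a factor $n^{O(n)}$ \cite{GLS}, which improves to $O(\log(1+m/n))^{n/2}$ for polytopes with $m$ facets by the inequalities of \cite{Ball,BP}. Barvinok and Rudelson \cite{BR} obtain a factor exponential in $m-n$. Approximation schemes exist for special families, such as truncated independent set polytopes of bounded-degree graphs \cite{GS,BRe}. To our knowledge, for a general polytope with $n^2$ facets no deterministic algorithm was known that achieves a factor $2^{O(n)}$ in time $2^{o(n)}$.

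Abernethy and Hazan \cite{AH} observed that simulated annealing is a deterministic convex method in disguise. The means of its Boltzmann distributions solve entropy-regularized convex programs, and the Hessian of the log partition function, a covariance matrix, dictates how fast one may cool. They use this to implement an interior point method by sampling. We go in the opposite direction, and replace the sampling by convex optimization. Our results are as follows.

\begin{enumerate}
\item We give a {\bf deterministic quasi-polynomial time} algorithm that approximates the volume within $e^{\epsilon n}$, for any $\epsilon\ge 1/\textnormal{polylog}(n)$ (Theorem~\ref{thm:main}). Equivalently, it is an approximation scheme for the volume radius $\vol(\K)^{1/n}$. It applies to every polytope described by a linear program, including those given by facets or by vertices, and zonotopes.

\item We show that improving the factor to $\exp(n^{1-\kappa})$ for this class, in quasi-polynomial time, is {\bf equivalent} to derandomizing promise-$\mathsf{BPP}$ in quasi-polynomial time, and equivalent to reaching $1+\epsilon$ (Theorem~\ref{thm:complete}). The exponent $3/2$ of $1/\epsilon$ in our running time cannot be lowered below $1/3$ without proving $\mathsf{NEXP}\not\subseteq\mathsf{P/poly}$.

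\item For polytopes given by a list of vertices, we show that a factor $\exp(n^{1-\kappa})$ would derandomize circuits of polylogarithmic depth (Theorem~\ref{thm:vertices}).
\end{enumerate}

Two things are left open. Both the algorithm and the reductions take quasi-polynomial rather than polynomial time. Also, the hardness results do not cover polytopes given by facets without auxiliary variables, where better factors may be within reach.

\paragraph*{The Problem of Volume Approximation}
The input is a system of $m$ rational linear inequalities that defines a nonempty bounded set $P\subset\reals^d$, together with a number $n\le d$. We want the volume of
\begin{equation}\label{eq:K}
\K=\{x\in\reals^n : (x,y)\in P\text{ for some }y\in\reals^{d-n}\}.
\end{equation}
We call such a set an \emph{LP polytope}. Linear programming detects whether $\vol(\K)=0$. If the volume is positive, then $x$ extends to a coordinate system on the affine hull of $P$, so we may take $P$ full-dimensional, with $d<m$.

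In deterministic polynomial time one can sandwich $P$ between concentric homothetic ellipsoids of ratio $(d+1)\sqrt d$ \cite[Theorem 4.6.1]{GLS}. We turn them approximately into balls by a translation and a rational lower triangular map, taken from an $LDL^\top$ factorization with square roots rounded within a factor $2$. Such a map respects \eqref{eq:K} and multiplies $\vol(\K)$ by a known number. Writing $B$ for the Euclidean unit ball, our algorithm may therefore assume
\begin{equation}\label{eq:round}
P=\{z: a_i^\top z\le1,\ i\in[m]\},\qquad B\subseteq P\subseteq RB,\qquad R=2m^2 .
\end{equation}
In particular $|a_i|\le1$ and $B\subseteq\K\subseteq RB$.

\subsection{Preliminaries}
Quasi-polynomial means $\exp(\log^{O(1)}(\cdot))$. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|_p$ for the $L^p$ norm under the standard Gaussian measure on $\reals^D$. The space of polynomials of degree at most $k$ is $\Pol_k$. A function $f\in L^2$ has a Hermite expansion $f=\sum_{\ell\ge0}f^{=\ell}$, and the \emph{noise operator} is $U_zf=\sum_\ell z^\ell f^{=\ell}$. For $\rho\in[0,1]$,
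\[
U_\rho f(\xi)=\E_{\xi'}f\big(\rho\xi+\sqrt{1-\rho^2}\,\xi'\big),
\]
so $U_\rho$ is self-adjoint and contracts every $L^p$. We use the following facts, none of which depends on $D$.

\emph{Hypercontractivity} \cite[Chapter 5]{Janson}. If $1<p\le p'$ and $\rho^2\le(p-1)/(p'-1)$, then $\|U_\rho f\|_{p'}\le\|f\|_p$. Also $\|q\|_p\le(p-1)^{k/2}\|q\|_2$ for $q\in\Pol_k$ and $p\ge2$.

\emph{Complex contractivity} \cite{Weissler,Epperson}. If $z\in\mathbb C$ satisfies $|1-z^2|\le2(1-|z|^2)$, then $\|U_zf\|_4\le\|f\|_4$ for all polynomials $f$.

\emph{Log-Sobolev and Poincar\'e inequalities} \cite{BGL}. If $\nu\propto e^{-V}$ with $\nabla^2V\succeq I/s$, then $\KL(\mu,\nu)\le\frac s2\E_\mu|\nabla\log\frac{d\mu}{d\nu}|^2$ and $\textnormal{Var}_\nu f\le s\,\E_\nu|\nabla f|^2$.

\subsection{Structure of this paper}
Section~\ref{sec:anneal} describes annealing and recasts it as a convex problem over functions. Section~\ref{sec:poly} explains how pointwise constraints on functions can be enforced by small matrices. Section~\ref{sec:equiv} combines the two into the algorithm, and Section~\ref{sec:hard} proves the hardness results. The appendix contains the proof of an approximation theorem stated in Section~\ref{sec:poly}.

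\section{An Overview of Gaussian Annealing}\label{sec:anneal}

For a center $y\in\reals^n$ and a temperature $t>0$, consider the Boltzmann distribution on $\K$ with density proportional to $\exp(-|x-y|^2/2t)$. Let $\mu_t(y)$ be its mean and $\Sigma_t(y)$ its covariance. With $G$ a standard Gaussian vector, its \emph{free energy} is
\[
\Phi_t(y):=-\log\Pr[y+\sqrt t\,G\in\K]\ \ge0 .
\]
For fixed $t$ these distributions form an exponential family with parameter $y/t$. By the duality in \cite[Proposition 1]{AH}, applied with a Gaussian base measure, $\mu_t(y)$ is the central path point for the objective $-y/t$ and the corresponding entropic barrier. The identities behind that duality read
\begin{equation}\label{eq:derivs}
\nabla\Phi_t(y)=\frac{y-\mu_t(y)}t,\qquad 0\preceq\nabla^2\Phi_t(y)=\frac It-\frac{\Sigma_t(y)}{t^2}\preceq\frac It ,
\end{equation}
where the lower bound is Pr\'ekopa's theorem.

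At high temperature the free energy measures the volume, and at low temperature it measures feasibility. Indeed,
\begin{equation}\label{eq:ends}
\Phi_t(0)\le\frac n2\log(2\pi t)-\log\vol(\K)+\frac{R^2}{2t},\qquad \Phi_t(y)\ge\frac{\dist(y,\K)^2}{2t}.
\end{equation}
The first inequality bounds the Gaussian density from below on $RB$. The second follows by enclosing $\K$ in a halfspace.

\subsection{Cooling as a convex problem}

To pass from one temperature to the next, we move the center deterministically and add fresh noise. The following lemma shows that little is lost by doing so.

\begin{lemma}\label{lem:step}
For all $s,t>0$ and $y\in\reals^n$,
\[
\min_{u\in\reals^n}\Big\{\frac{|u|^2}{2s}+\E\,\Phi_t(y+u+\sqrt s\,G)\Big\}\le\Phi_{t+s}(y)+\frac{ns^2}{2t^2}.
\]
\end{lemma}
\begin{proof}
Let $u$ be the minimizer and let $\mu$ be the law of $V=y+u+\sqrt s\,G$. Optimality gives $u/s=-\E\nabla\Phi_t(V)$. Let $\nu$ have density $e^{\Phi_{t+s}(y)-\Phi_t(\cdot)}$ with respect to $N(y,sI)$. It is a probability measure, because variances add under convolution. The left side of the lemma equals $\Phi_{t+s}(y)+\KL(\mu,\nu)$. As $\Phi_t$ is convex, we may apply the log-Sobolev inequality to $\nu$, and then the Poincar\'e inequality to $\mu$:
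\[
\KL(\mu,\nu)\le\frac s2\,\E\Big|\frac us+\nabla\Phi_t(V)\Big|^2
=\frac s2\sum_{i=1}^n\textnormal{Var}\big(\partial_i\Phi_t(V)\big)
\le\frac{s^2}2\,\E\|\nabla^2\Phi_t(V)\|_F^2 .
\]
By \eqref{eq:derivs} the last expectation is at most $n/t^2$.
\end{proof}

The optimal move is $u=\frac st\E[\mu_t(V)-V]$, a step toward the mean of the Boltzmann distribution. The lemma also tells us how to cool. Fix a rational $\eta\in(0,1/4]$, put $\Lambda=\log(m/\eta)$, and use the schedule
\begin{equation}\label{eq:schedule}
t_j=\frac{R^2}{\eta}(1+\eta)^{-j}\quad(0\le j\le L),\qquad s_j=t_j-t_{j+1}\quad(j<L),\qquad s_L=t_L ,
\end{equation}
where $L=O(\Lambda/\eta)$ is the first index with $t_L\le\eta^4/2n$. The number we want is
\[
W:=\frac n2\log(2\pi t_0)-\log\vol(\K),
\]
and \eqref{eq:round} gives $0\le W=O(n\Lambda)$.

Let $\xi=(\xi_1,\dots,\xi_L)$ be independent standard Gaussian vectors in $\reals^n$. A \emph{policy} is a tuple $u=(u_0,\dots,u_L)$ of square integrable $\reals^n$-valued functions of $\xi$, where $u_j$ depends only on $\xi_1,\dots,\xi_j$. Its endpoint and cost are
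\[
X(u):=\sum_{j=0}^Lu_j+\sum_{j=1}^L\sqrt{s_{j-1}}\,\xi_j,\qquad \cost(u):=\sum_{j=0}^L\frac{\E|u_j|^2}{2s_j}.
\]
Minimizing the cost subject to $X(u)\in\K$ is a convex problem in $u$, and its value is close to $W$. This is a discrete-time form of the variational formula of Bou\'e and Dupuis \cite{BD,Lehec}.

\begin{proposition}\label{prop:control}
\textnormal{(a)} Some policy has $X(u)\in\K$ almost surely and $\cost(u)\le W+O(n\eta\Lambda)$.

\textnormal{(b)} Every policy with $\Pr[X(u)\notin(1+4\eta)\K]\le\eta^2/2$ has $\cost(u)\ge W-O(n\eta\Lambda)$.
\end{proposition}
\begin{proof}
(a) Start at $y_0=0$. For $j<L$ let $u_j$ be the minimizer in Lemma~\ref{lem:step} for $(y,s,t)=(y_j,s_j,t_{j+1})$, which is a continuous function of $y_j$, and put $y_{j+1}=y_j+u_j+\sqrt{s_j}\,\xi_{j+1}$. Since $s_j/t_{j+1}=\eta$, taking expectations and summing gives
\[
\sum_{j<L}\frac{\E|u_j|^2}{2s_j}+\E\,\Phi_{t_L}(y_L)\le\Phi_{t_0}(0)+\frac{Ln\eta^2}2 .
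\]
Let $u_L$ move $y_L$ to the nearest point of $\K$. By the two inequalities in \eqref{eq:ends}, the total cost is at most $W+\eta/2+Ln\eta^2/2$.

(b) Take one more independent Gaussian vector $\xi_{L+1}$ and form the increments $I_j=u_j+\sqrt{s_j}\,\xi_{j+1}$ for $0\le j\le L$. The increments $I_0,\dots,I_{j-1}$ determine $\xi_1,\dots,\xi_j$, so conditionally on them $I_j\sim N(u_j,s_jI)$. By the chain rule, $\cost(u)$ is the divergence of the law of $(I_0,\dots,I_L)$ from the product of the measures $N(0,s_jI)$.

Consider the event $\sum_jI_j\in(1+5\eta)\K$. Let $\alpha$ be its probability under the policy and $\beta$ its probability under the product measure. Under the policy the sum is $X(u)+\sqrt{t_L}\,\xi_{L+1}$. By Markov's inequality the second term lies in $\eta B\subseteq\eta\K$ except with probability $\eta^2/2$, so $\alpha\ge1-\eta^2$. Under the product measure the sum is $N(0,t_0I)$. Bounding its density by the value at the origin gives $\log(1/\beta)\ge W-5n\eta$. By data processing, with $H$ the binary entropy,
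\[
\cost(u)\ge\alpha\log(1/\beta)-H(\alpha)\ge(1-\eta^2)(W-5n\eta)-2\eta . \qedhere
\]
\end{proof}

\section{An Overview of Polynomial Relaxations}\label{sec:poly}

The problem of the last section has infinitely many variables and constraints. We would like to keep only the low-degree Hermite coefficients of a policy. The obstacle is that truncation destroys pointwise inequalities.

It does preserve a weaker property, which underlies Lasserre's outer approximations to the cone of nonnegative functions \cite{Lasserre}. Say that $p\in L^2$ is \emph{$k$-nonnegative} if
\[
\E[p\,q^2]\ge0\qquad\text{for all }q\in\Pol_k .
\]
This is a linear matrix inequality of size $\binom{D+k}k$. It involves only the Hermite coefficients of $p$ up to degree $2k$.

We need a converse with two features. The degree must not depend on $D$, and it must be polylogarithmic in the error, because we will take a union bound over $m$ constraints. Both become possible after applying a little noise, thanks to the following theorem, which is proved in Appendix~\ref{app:square}.

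\begin{theorem}\label{thm:square}
For $\eta,\delta\in(0,1/4]$ there is an explicit $k=k(\eta,\delta)=O(\eta^{-3/2}\log^7(1/\delta))$ with the following property. For every $D$ and every measurable $f:\reals^D\to[0,1]$ there is $q\in\Pol_k$ with $\|U_{1-\eta}f-q^2\|_2\le\delta$.
\end{theorem}

\begin{corollary}\label{cor:nonneg}
If $p$ is $k(\eta,\delta)$-nonnegative, then $\E\max\{0,-U_{1-\eta}p\}\le\delta\|p\|_2$.
\end{corollary}
\begin{proof}
Let $f$ be the indicator of $\{U_{1-\eta}p<0\}$ and take $q$ from Theorem~\ref{thm:square}. The expectation in question is
\[
-\E[f\,U_{1-\eta}p]=-\E[p\,U_{1-\eta}f]\le-\E[p\,q^2]+\delta\|p\|_2\le\delta\|p\|_2. \qedhere
\]
\end{proof}

\section{The Equivalence of Annealing and Semidefinite Programming}\label{sec:equiv}

We now write down a finite program for the whole annealing run and show that it has nearly the same value. Truncation takes a policy to a solution of the program, and noise takes a solution back to a policy that ends near $\K$.

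\subsection{The annealing program}

Set $\delta=\eta^3/(4m(R+1))$ and $k=k(\eta,\delta)$. The unknowns are a policy $u$ and a map $Y:\reals^{nL}\to\reals^{d-n}$, all of whose coordinates lie in $\Pol_{2k}$. With $Z=(X(u),Y)$, the program is
\begin{equation}\label{eq:sdp}
\begin{aligned}
\text{minimize}\quad&\cost(u)\\
\text{subject to}\quad&\E|Z|^2\le4R^2,\\
&1+\eta-a_i^\top Z\ \text{ is $k$-nonnegative for each } i\in[m].
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:upper}
Program \eqref{eq:sdp} has a solution of cost at most $W+O(n\eta\Lambda)$ for which $\E|Z|^2\le R^2$ and each $1-a_i^\top Z$ is $k$-nonnegative.
\end{lemma}
\begin{proof}
Take the policy of Proposition~\ref{prop:control}(a), and let $Y$ be the shortest vector with $(X(u),Y)\in P$. Project every coordinate of $u$ and $Y$ orthogonally onto $\Pol_{2k}$. The projection introduces no new variables into a function, so the result is a policy. It fixes affine functions, so the new $Z$ is the projection of the old one. It does not increase $L^2$ norms, and it does not change inner products with $q^2\in\Pol_{2k}$.
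\end{proof}

\begin{lemma}\label{lem:lower}
Every feasible solution of \eqref{eq:sdp} has cost at least $W-O(n\eta\Lambda)$.
\end{lemma}
\begin{proof}
Let $\rho=1-\eta$ and $p_i=1+\eta-a_i^\top Z$, so that $\|p_i\|_2\le2(R+1)$. By Corollary~\ref{cor:nonneg} and Markov's inequality,
\[
\Pr[\,U_\rho p_i<-\eta\text{ for some }i\,]\le\frac{2m(R+1)\delta}\eta=\frac{\eta^2}2 .
\]
Outside this event $U_\rho Z\in(1+2\eta)P$, and hence $U_\rho X(u)\in(1+2\eta)\K$.

Now $u'=\rho^{-1}U_\rho u$ is a policy with $\cost(u')\le\rho^{-2}\cost(u)$. Since $U_\rho\xi_j=\rho\xi_j$, its endpoint is $X(u')=\rho^{-1}U_\rho X(u)$. As $(1+2\eta)/\rho\le1+4\eta$, Proposition~\ref{prop:control}(b) applies to $u'$. Thus $\cost(u)\ge\rho^2(W-O(n\eta\Lambda))$, and the lemma follows from $W=O(n\Lambda)$.
\end{proof}

\subsection{The deterministic algorithm}

\begin{algorithm}
\textbf{Input:} an LP polytope $\K$ and an accuracy $\epsilon\in(0,1/2]$\\
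Bring $P$ to the form \eqref{eq:round}\\
Choose $\eta\approx c\,\epsilon/\log(m/\epsilon)$ for a small constant $c$, and form the schedule \eqref{eq:schedule}\\
Find a near-optimal feasible solution $(u,Y)$ of \eqref{eq:sdp} by the ellipsoid method\\
Return $(2\pi t_0)^{n/2}e^{-\cost(u)}$, corrected for the change of variables in line 2
\caption{\alg}
\end{algorithm}

We can now state the main theorem.

\begin{theorem}\label{thm:main}
Given an LP polytope $\K\subset\reals^n$ described by $m$ inequalities, and $\epsilon\in(0,1/2]$, \alg\ returns a number between $e^{-\epsilon n}\vol(\K)$ and $e^{\epsilon n}\vol(\K)$. It is deterministic, and its running time is $\exp(O(\epsilon^{-3/2}\log^{10}(m/\epsilon)))$ times a polynomial in the input length.
\end{theorem}
\begin{proof}
We first check that \eqref{eq:sdp} can be solved. Write all polynomials in the monomial basis of the variables $\sqrt{s_{j-1}}\,\xi_j$. These variables have rational moments, so the program has rational data. Its size, apart from the bit lengths of the $a_i$, is
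\[
(mL)^{O(k)}=\exp\big(O(\epsilon^{-3/2}\log^{10}(m/\epsilon))\big).
\]
The constraints are convex quadratic inequalities and linear matrix inequalities, so they can be separated exactly in time polynomial in this size. A bound on the cost, together with $\E|Z|^2\le4R^2$, bounds all the unknowns in $L^2$.

Let $c^*$ be the cost of the solution in Lemma~\ref{lem:upper}. Perturb each of $u_0,\dots,u_L,Y$ by at most $r$ in $L^2$. Then $Z$ moves by at most $(L+2)r$. Since $\|q\|_4^2\le3^k\|q\|_2^2$ on $\Pol_k$, each $\E[(a_i^\top Z)q^2]$ moves by at most $3^k(L+2)r\,\E q^2$. So for some $r=3^{-k}(\eta/m)^{O(1)}$, all such perturbations are feasible and cost at most $c^*+\eta$.

The Gram matrix of the monomials is rational and positive definite, with encoding length polynomial in the size of the program. These outer and inner $L^2$ radii therefore give Euclidean radii whose logarithms are polynomial in that size. The ellipsoid method with bisection on the cost \cite[Chapter 3]{GLS} then finds a feasible solution of cost at most $c^*+2\eta$ within the stated time.

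By Lemmas~\ref{lem:upper} and~\ref{lem:lower}, this solution has $|\cost(u)-W|=O(n\eta\Lambda)$. For $c$ small enough the error is at most $\epsilon n/2$, which leaves room for evaluating line 5 numerically.
\end{proof}

For example, the number of linear extensions of an $n$-element poset is $n!$ times the volume of its order polytope. It can therefore be approximated within $e^{\epsilon n}$ in deterministic quasi-polynomial time. The entropy method of Kahn and Kim \cite{KK} gives a factor $2^{O(n)}$ in polynomial time.

\section{The Equivalence of Volume Approximation and Derandomization}\label{sec:hard}

For a Boolean circuit $C$ with $N$ inputs, let $\acc(C)$ be the fraction of inputs that it accepts. Estimating $\acc(C)$ within $1/10$ is the canonical hard problem for promise-$\mathsf{BPP}$. We take all gates to be NOR gates of fan-in two. The $S\ge2$ wires are numbered in topological order, with the inputs first and the output gate last. In this section $|\cdot|_1$ is the $\ell_1$ norm.

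\subsection{A well-conditioned linear program for every circuit}

The usual linear program for a circuit is correct on Boolean inputs, but it may double an error at each layer. Volumes cannot see such a fragile computation. We make it stable by encoding the wires with low-degree polynomials, in the manner of Feige and Kilian \cite{FK}.

\begin{lemma}\label{lem:lp}
In time $S^{O(\log S)}$ one can construct an LP polytope $Q\subseteq[0,1]^{N+1}$ such that, for every $\sigma\in\{0,1\}^N$, we have $(\sigma,C(\sigma))\in Q$ and
\[
|o-C(\sigma)|\le2|x-\sigma|_1\qquad\text{for all }(x,o)\in Q .
\]
\end{lemma}
\begin{proof}
Let $\ell=\lceil\log_2S\rceil$ and let $\F$ be a prime field with $4\ell S\le|\F|\le8\ell S$. Give the wires distinct labels $\hat 1,\dots,\hat S\in\{0,1\}^\ell\subset\F^\ell$. Let $\chi_j$ be the multilinear polynomial that equals $1$ at $\hat\jmath$ and $0$ on the rest of $\{0,1\}^\ell$. On input $\sigma$, with wire values $w_1,\dots,w_S$, the state after $j$ wires is encoded by $f_j=\sum_{i\le j}w_i\chi_i$.

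The variables are $x\in[0,1]^N$, a probability distribution $\pi_{j,z}$ on $\F$ for each $0\le j\le S$ and $z\in\F^\ell$, and the auxiliary distributions below. We require $\pi_{0,z}$ to be the point mass at $0$, and we set $o=\pi_{S,\hat S}(1)$.
\begin{itemize}
\item For each input wire $j$ and each $z$ there is a distribution on pairs $(\alpha,\beta)\in\F\times\{0,1\}$. Under it, $\alpha$ must have law $\pi_{j-1,z}$, the bit $\beta$ must equal $1$ with probability $x_j$, and $\alpha+\beta\chi_j(z)$ must have law $\pi_{j,z}$.
\item For each gate $j=\textnormal{NOR}(a,b)$ and each $z$, let $\Gamma:\F\to\F^\ell$ be the curve of degree at most two with $\Gamma(0)=\hat a$, $\Gamma(1)=\hat b$ and $\Gamma(2)=z$. There is a distribution on univariate polynomials $g$ of degree at most $2\ell$. Under it, $g(r)$ must have law $\pi_{j-1,\Gamma(r)}$ for every $r\in\F$, and $g(2)+(1-g(0))(1-g(1))\chi_j(z)$ must have law $\pi_{j,z}$.
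\end{itemize}
These are $S^{O(\log S)}$ linear constraints on variables in $[0,1]$. For $x=\sigma$ they are satisfied by point masses at the true values, with $g=f_{j-1}\circ\Gamma$. Hence $(\sigma,C(\sigma))\in Q$.

Now fix any feasible point and any $\sigma$, and define the error $e_j=\max_z\big(1-\pi_{j,z}(f_j(z))\big)$. Then $e_0=0$. At an input wire a union bound gives $e_j\le e_{j-1}+|x_j-\sigma_j|$. At a gate, fix $z$ and let $\lambda=\Pr[g\ne f_{j-1}\circ\Gamma]$. Two distinct polynomials of degree at most $2\ell$ agree on at most a fraction $1/2S$ of $\F$. Averaging over $r$ therefore gives $\lambda(1-1/2S)\le e_{j-1}$. When $g=f_{j-1}\circ\Gamma$ the new value is $f_j(z)$, so $e_j\le e_{j-1}/(1-1/2S)$. Altogether
\[
|o-C(\sigma)|\le e_S\le(1-1/2S)^{-S}|x-\sigma|_1\le2|x-\sigma|_1. \qedhere
\]
\end{proof}

\subsection{From circuits to volumes}

\begin{lemma}\label{lem:gadget}
Let $M=N+1$. In time $S^{O(\log S)}$ one can construct an LP polytope $\K\subset\reals^M$ such that any estimate of $\vol(\K)$ with relative error $10^{-4}M^{-2}$ yields $\acc(C)$ within $1/10$.
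\end{lemma}
\begin{proof}
Let $B_1$ be the unit $\ell_1$ ball of $\reals^M$ and let $\tau=1/(100M^3)$. Define
\[
Q'=\{(2x-\mathbf 1,h):(x,o)\in Q,\ 0\le h\le o\},\qquad \K=B_1+\tau Q' .
\]
The $2^M$ facets of $B_1$ are congruent, and lie on the hyperplanes $v^\top z=1$ with $v=(2\sigma-\mathbf 1,\pm1)$. For $x\in[0,1]^N$ we have $(2\sigma-\mathbf1)^\top(2x-\mathbf1)=N-2|x-\sigma|_1$. So by Lemma~\ref{lem:lp}, the maximum of $v^\top z$ over $Q'$ is $N+C(\sigma)$ when the last sign is positive, and $N$ when it is negative. Its average over the facets is $N+\acc(C)/2$.

Expand $\vol(\K)$ in mixed volumes \cite[Section 5.1]{Schneider}. The linear term is given by the facet formula. The other terms are nonnegative, and are bounded by monotonicity using $Q'\subseteq MB_1$. This gives
\[
\frac{\vol(\K)}{\vol(B_1)}=1+M\tau\Big(N+\frac{\acc(C)}2\Big)+\mathcal E,\qquad
0\le\mathcal E\le\sum_{j\ge2}\binom Mj(M\tau)^j\le(M^2\tau)^2=\frac{M\tau}{100}.
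\]
The ratio is less than $2$, and the allowed relative error is $M\tau/100$. So $\acc(C)$ is determined within $6/100$.
\end{proof}

\begin{theorem}\label{thm:complete}
For every fixed $\kappa\in(0,1)$ the following are equivalent.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item Every problem in promise-$\mathsf{BPP}$ is solvable in deterministic quasi-polynomial time.
\item The volume of an LP polytope can be approximated within $1+\epsilon$ deterministically, in time quasi-polynomial in the input length and $1/\epsilon$.
\item The volume of an LP polytope in $\reals^n$ can be approximated within $\exp(n^{1-\kappa})$ in deterministic quasi-polynomial time.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume (i). Linear programming provides a membership oracle for $\K$. So by \cite{DFK}, distinguishing $\vol(\K)\le V$ from $\vol(\K)\ge(1+\epsilon/3)V$ is in promise-$\mathsf{BPP}$, with $1/\epsilon$ written in unary. Bisection on $\log V$ gives (ii), which clearly implies (iii).

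Assume (iii), and run the algorithm on the product of $r$ copies of the polytope from Lemma~\ref{lem:gadget}. The $r$-th root of the answer approximates $\vol(\K)$ within $\exp((rM)^{1-\kappa}/r)\le\exp(Mr^{-\kappa})$. Taking $r=\lceil(10^5M^3)^{1/\kappa}\rceil$ gives $\acc(C)$ within $1/10$ in quasi-polynomial time, and (i) follows.
\end{proof}

By taking $r$ at least as large as the description of $\K$, the hard instances can be given length polynomial in their dimension. On such instances Theorem~\ref{thm:main} achieves $\exp(n/\log^An)$ in quasi-polynomial time, for every constant $A$. The reduction also explains why our running time is exponential in a power of $1/\epsilon$.

\begin{corollary}
If a deterministic algorithm meets the guarantee of Theorem~\ref{thm:main} with $\epsilon^{-3/2}$ replaced by $\epsilon^{-c}$ in the running time, for some $c<1/3$, then $\mathsf{NEXP}\not\subseteq\mathsf{P/poly}$.
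\end{corollary}
\begin{proof}
Lemma~\ref{lem:gadget} needs $\epsilon=\Theta(N^{-3})$. For circuits of polynomial size we could thus estimate $\acc(C)$ in time $\exp(N^{3c}\log^{O(1)}N)=2^{o(N)}$. Williams \cite{Williams} showed that time $2^N/N^{\omega(1)}$ for this task implies the separation.
\end{proof}

\subsection{Polytopes given by their vertices}

A shallow circuit can be built directly into the facets of a convex hull, with no auxiliary variables.

\begin{theorem}\label{thm:vertices}
Suppose that, for some $\kappa>0$, the volume of the convex hull of a list of rational points in $\reals^n$ can be approximated within $\exp(n^{1-\kappa})$ in deterministic quasi-polynomial time. Then $\acc(C)$ can be estimated within $1/10$ in deterministic quasi-polynomial time for circuits of polylogarithmic depth.
\end{theorem}
\begin{proof}
Let $\gamma=1/(1000S^2)$, let $\Delta_j\ge1$ be the depth of gate $j$, and let $\mathbf e_1,\dots,\mathbf e_S$ be the standard basis. For $p\in\reals^S$ define $w_j(p)=(1+p_j)/2$ if $j$ is an input, and $w_j(p)=(1-p_j)/\gamma^{\Delta_j}$ if $j$ is a gate. To a gate $j=\textnormal{NOR}(a,b)$ attach the inequality
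\[
w_j(p)\ge\theta_j-w_a(p)-w_b(p),
\]
where $\theta_j=1$ for $j<S$ and $\theta_S=\theta\in\{1/2,1\}$. After multiplication by $\gamma^{\Delta_j}$ it reads $\mathbf n_j^\top p\le r_j$, with $r_j\in[1-\gamma,1+2\gamma]$. The vector $\mathbf n_j-\mathbf e_j$ is supported on $\{a,b\}$, has $\ell_1$ norm at most $2\gamma$, and is nonnegative in the gate coordinates. Put $v_j=\mathbf n_j/r_j$, and let $\K_\theta$ be the convex hull of the points $\pm\mathbf e_j$ for inputs and $\mathbf e_j,v_j$ for gates. These points have $\ell_1$ norm at most $1+4\gamma$ and nonnegative gate coordinates, so
\[
\vol(\K_\theta)\le(1+4\gamma)^S\,2^N/S!\,.
\]

For an input $\sigma$, define $p(\sigma)$ by letting $w_j$ be the value of wire $j$ for $j<S$, and $w_S=\theta\,C(\sigma)$. Every listed point $v$ satisfies $v^\top p(\sigma)\le1$. Equality holds for the following $S$ points: $(2\sigma_j-1)\mathbf e_j$ for each input, $\mathbf e_j$ for each gate of value $0$, and $v_j$ for each gate of value $1$. Let $T_\sigma$ be the simplex that they span with the origin. Their matrix is triangular, so $\vol(T_\sigma)\ge(1+2\gamma)^{-S}/S!$.

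The simplices $T_\sigma$ are cones over subsets of distinct facets, so their interiors are disjoint. Each occupies a fraction at least $2^{-N}(1-6S\gamma)$ of $\K_\theta$. Hence the accepting simplices occupy a fraction $\acc(C)\pm6S\gamma$, and at most a fraction $6S\gamma$ lies outside all the simplices.

Changing $\theta$ from $1/2$ to $1$ multiplies $v_S$ by a known number $1+\beta$, with $\gamma^{\Delta_S}/3\le\beta\le\gamma^{\Delta_S}$, and moves no other point. Thus $\K_{1/2}\subseteq\K_1\subseteq(1+\beta)\K_{1/2}$. The cones generated by the $T_\sigma$ do not change. The volume in an accepting cone is multiplied by exactly $1+\beta$, the volume in a rejecting cone stays the same, and the remaining volume is multiplied by a number between $1$ and $(1+\beta)^S\le1+2S\beta$. Therefore
\[
\left|\frac1\beta\Big(\frac{\vol(\K_1)}{\vol(\K_{1/2})}-1\Big)-\acc(C)\right|\le6S\gamma+12S^2\gamma<\frac1{50}.
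\]
It suffices to know both volumes with relative error $\beta/100$.

Place $r$ copies of $\K_\theta$ in orthogonal coordinate subspaces, and let $\K'$ be the convex hull of their union. The gauge of $\K'$ is the sum of the gauges of the copies. Integrating $e^{-\textnormal{gauge}}$ gives $(rS)!\,\vol(\K')=(S!\,\vol(\K_\theta))^r$. As in Theorem~\ref{thm:complete}, taking $r$-th roots achieves the required accuracy with $r=S^{O(\Delta_S/\kappa)}$, which is quasi-polynomial.
\end{proof}

The conclusion covers identity testing for arithmetic formulas and symbolic determinants, whose derandomization implies circuit lower bounds by Kabanets and Impagliazzo \cite{KI}.

\subsection{Some history on the ingredients}

In continuous time, the optimal policy of Section~\ref{sec:anneal} is F\"ollmer's drift \cite{Lehec}, which is closely related to Eldan's stochastic localization \cite{Eldan}. Discretizations on a geometric time grid with error nearly linear in the dimension appear in the analysis of diffusion models \cite{Benton}. Convex hierarchies were used by Risteski \cite{Risteski} to approximate free energies of dense and low threshold rank Ising models.

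Approximating a function by the square of a low-degree polynomial is central to the lower bounds of Lee, Raghavendra and Steurer \cite{LRS}. The first step in our proof of Theorem~\ref{thm:square}, where a function becomes nearly constant in ratio under a random restriction, follows the local hyperconcentration method for Gaussian threshold functions \cite{Kane,OST}. Lemma~\ref{lem:L4} below is a Gaussian, dual form of the heat smoothing estimates of \cite{MN,EI}.

Lemma~\ref{lem:lp} is a linear programming counterpart of the refereed games of \cite{FK}, and is related to no-signaling proofs \cite{KRR}. Hrube\v s \cite{Hrubes} earlier related circuit size to the nonnegative rank of slightly perturbed matrices. What we need in addition is that the perturbation be only polynomially small.

\begin{thebibliography}{99}\small
\bibitem{AH} J. Abernethy and E. Hazan. Faster convex optimization: simulated annealing with an efficient universal barrier. arXiv:1507.02528, 2015.
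\bibitem{BGL} D. Bakry, I. Gentil, and M. Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.
\bibitem{Ball} K. Ball. Volume ratios and a reverse isoperimetric inequality. \emph{J. London Math. Soc.}, 1991.
\bibitem{BP} K. Ball and A. Pajor. Convex bodies with few faces. \emph{Proc. Amer. Math. Soc.}, 1990.
\bibitem{BF} I. B\'ar\'any and Z. F\"uredi. Computing the volume is difficult. \emph{Discrete Comput. Geom.}, 1987; Approximation of the sphere by polytopes having few vertices. \emph{Proc. Amer. Math. Soc.}, 1988.
\bibitem{BR} A. Barvinok and M. Rudelson. A quick estimate for the volume of a polyhedron. \emph{Israel J. Math.}, 2024.
\bibitem{BRe} F. Bencs and G. Regts. Approximating the volume of a truncated relaxation of the independence polytope. Preprint, 2024.
\bibitem{Benton} J. Benton, V. De Bortoli, A. Doucet, and G. Deligiannidis. Nearly $d$-linear convergence bounds for diffusion models via stochastic localization. \emph{ICLR}, 2024.
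\bibitem{BD} M. Bou\'e and P. Dupuis. A variational representation for certain functionals of Brownian motion. \emph{Ann. Probab.}, 1998.
\bibitem{CV} B. Cousins and S. Vempala. Gaussian cooling and $O^*(n^3)$ algorithms for volume and Gaussian volume. \emph{SIAM J. Comput.}, 2018.
\bibitem{DV} D. Dadush and S. Vempala. Near-optimal deterministic algorithms for volume computation via M-ellipsoids. \emph{Proc. Natl. Acad. Sci.}, 2013.
\bibitem{DF} M. Dyer and A. Frieze. On the complexity of computing the volume of a polyhedron. \emph{SIAM J. Comput.}, 1988.
\bibitem{DFK} M. Dyer, A. Frieze, and R. Kannan. A random polynomial-time algorithm for approximating the volume of convex bodies. \emph{J. ACM}, 1991.
\bibitem{Eldan} R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.}, 2013.
\bibitem{Elekes} G. Elekes. A geometric inequality and the complexity of computing volume. \emph{Discrete Comput. Geom.}, 1986.
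\bibitem{Epperson} J. Epperson. The hypercontractive approach to exactly bounding an operator with complex Gaussian kernel. \emph{J. Funct. Anal.}, 1989.
\bibitem{EI} A. Eskenazis and P. Ivanisvili. Polynomial inequalities on the Hamming cube. \emph{Probab. Theory Related Fields}, 2020.
\bibitem{FK} U. Feige and J. Kilian. Making games short. \emph{STOC}, 1997.
\bibitem{GS} D. Gamarnik and D. Smedira. Computing the volume of a restricted independent set polytope deterministically. Preprint, 2023.
\bibitem{GLS} M. Gr\"otschel, L. Lov\'asz, and A. Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1993.
\bibitem{Hrubes} P. Hrube\v s. On $\epsilon$-sensitive monotone computations. \emph{Comput. Complexity}, 2020.
\bibitem{Janson} S. Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.
\bibitem{KI} V. Kabanets and R. Impagliazzo. Derandomizing polynomial identity tests means proving circuit lower bounds. \emph{Comput. Complexity}, 2004.
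\bibitem{KK} J. Kahn and J. H. Kim. Entropy and sorting. \emph{J. Comput. System Sci.}, 1995.
\bibitem{KRR} Y. T. Kalai, R. Raz, and R. Rothblum. How to delegate computations: the power of no-signaling proofs. \emph{STOC}, 2014.
\bibitem{Kane} D. Kane. A small PRG for polynomial threshold functions of Gaussians. \emph{FOCS}, 2011.
\bibitem{Lasserre} J. B. Lasserre. A new look at nonnegativity on closed sets and polynomial optimization. \emph{SIAM J. Optim.}, 2011.
\bibitem{LRS} J. R. Lee, P. Raghavendra, and D. Steurer. Lower bounds on the size of semidefinite programming relaxations. \emph{STOC}, 2015.
\bibitem{Lehec} J. Lehec. Representation formula for the entropy and functional inequalities. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 2013.
\bibitem{LV} L. Lov\'asz and S. Vempala. Simulated annealing in convex bodies and an $O^*(n^4)$ volume algorithm. \emph{J. Comput. System Sci.}, 2006.
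\bibitem{MN} M. Mendel and A. Naor. Nonlinear spectral calculus and super-expanders. \emph{Publ. Math. IH\'ES}, 2014.
\bibitem{OST} R. O'Donnell, R. Servedio, and L.-Y. Tan. Fooling Gaussian PTFs via local hyperconcentration. \emph{STOC}, 2020.
\bibitem{Risteski} A. Risteski. How to calculate partition functions using convex programming hierarchies: provable bounds for variational methods. \emph{COLT}, 2016.
\bibitem{Schneider} R. Schneider. \emph{Convex Bodies: The Brunn--Minkowski Theory}. Cambridge University Press, 2014.
\bibitem{Weissler} F. Weissler. Two-point inequalities, the Hermite semigroup, and the Gauss--Weierstrass semigroup. \emph{J. Funct. Anal.}, 1979.
\bibitem{Williams} R. Williams. Improving exhaustive search implies superpolynomial lower bounds. \emph{SIAM J. Comput.}, 2013.
\end{thebibliography}

\appendix

\section{Smoothed Functions are Nearly Squares}\label{app:square}

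Here we prove Theorem~\ref{thm:square}. The plan is to approximate $\sqrt{U_{1-\eta}f}$ by a polynomial, first in $L^2$ and then in $L^4$, and to square the result.

\begin{lemma}\label{lem:L2}
Let $J\ge2$ be an integer, let $f:\reals^D\to[2^{-J},1]$ be measurable, and let $g=\sqrt{U_\rho f}$ with $\rho=1-\eta$. Then
\[
\sum_{\ell\ge k_0}\|g^{=\ell}\|_2^2\le2\cdot4^{-J},\qquad\text{where }k_0=288J^4/\eta .
\]
\end{lemma}
\begin{proof}
Let $b=\sqrt\eta/(12J)$ and $a=\sqrt{1-b^2}$. Write the Gaussian variable as $a\omega+b\zeta$, with $\omega,\zeta$ independent standard Gaussians, and fix $\omega$. Put $c=\sqrt{1-\rho^2a^2}\ge\sqrt\eta$ and $f_\omega(z)=f(\rho a\omega+cz)$. Then
\[
U_\rho f(a\omega+b\zeta)=U_rf_\omega(\zeta),\qquad r=\frac{\rho b}c\le\frac1{12J}.
\]
Until we average over $\omega$, all norms are taken in $\zeta$.

Let $\mu=\E f_\omega\in[2^{-J},1]$. Since $f_\omega\le1$, we have $\|f_\omega\|_{1+1/J}\le\mu^{J/(J+1)}\le2\mu$. Hypercontractivity from $L^{1+1/J}$ to $L^2$ gives $\|f_\omega^{=j}\|_2\le2\mu J^{j/2}$. Hence the polynomials $v_j=r^jf_\omega^{=j}/\mu$ satisfy
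\[
\|v_j\|_{2J}\le(2J)^{j/2}\|v_j\|_2\le2(\sqrt2\,Jr)^j\le2\cdot8^{-j}.
\]
Let $v=\sum_{j\ge1}v_j$ and $w=\sum_{j=1}^Jv_j$. Then $g(a\omega+b\zeta)=\sqrt\mu\sqrt{1+v(\zeta)}$. Both $v$ and $w$ have $L^{2J}$ norm at most $2/7$, and $\|v-w\|_{2J}\le8^{-J}$.

Let $T(x)=\sum_{i<J}c_ix^i$ be the Taylor polynomial of $\sqrt{1+x}$. The full series has $\sum_{i\ge1}|c_i|=1$. This fact for $|x|\le1$, and the Lagrange remainder for $x\ge0$, give $|\sqrt{1+x}-T(x)|\le|x|^J$ for all $x\ge-1$. Also, for $1\le i<J$, H\"older's inequality gives $\|v^i-w^i\|_2\le i(2/7)^{i-1}\|v-w\|_{2J}\le8^{-J}$. Therefore
\[
\|\sqrt{1+v}-T(w)\|_2\le(2/7)^J+8^{-J}\le2^{-J}.
\]
So for every $\omega$, the function $\zeta\mapsto g(a\omega+b\zeta)$ is within $2^{-J}$ of $\Pol_{J^2}$ in $L^2$.

The orthonormal Hermite polynomials in one variable satisfy
\[
h_\ell(a\omega+b\zeta)=\sum_j\binom\ell j^{1/2}a^{\ell-j}b^j\,h_{\ell-j}(\omega)h_j(\zeta).
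\]
Applying this in each coordinate and averaging the squared distance over $\omega$, we get
\[
\sum_\ell\|g^{=\ell}\|_2^2\,\Pr[\textnormal{Binomial}(\ell,b^2)>J^2]\le4^{-J}.
\]
For $\ell\ge k_0$ the binomial has mean at least $2J^2\ge8$, so the probability is at least $1/2$ by Chebyshev's inequality.
\end{proof}

Hermite truncation is badly behaved in $L^4$, so a different polynomial is needed there.

\begin{lemma}\label{lem:L4}
For $h\in L^4$, $\tau\in(0,1)$ and $k\ge0$, there is $q\in\Pol_k$ with
\[
\|U_{1-\tau}h-q\|_4\le\exp\big(-k(\tau/2)^{3/2}\big)\|h\|_4 .
\]
\end{lemma}
\begin{proof}
By density we may assume that $h$ is a polynomial. By duality it suffices to bound $\E[\psi\,U_{1-\tau}h]$ for each $\psi$ that is orthogonal to $\Pol_k$ and has $\|\psi\|_{4/3}=1$. The polynomial $F(z)=\E[\psi\,U_zh]$ vanishes to order at least $k+1$ at $0$. By complex contractivity, $|F|\le\|h\|_4$ on the lens $|1-z^2|<2(1-|z|^2)$.

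In terms of $w=(1-z)/(1+z)$ this lens is the sector $|\arg w|<\pi/3$. So $\varphi(z)=(1-w^{3/2})/(1+w^{3/2})$ maps it conformally onto the unit disc, with $\varphi(0)=0$. The Schwarz lemma gives $|F(z)|\le|\varphi(z)|^{k+1}\|h\|_4$. Finally, $0\le\varphi(1-\tau)\le1-(\tau/2)^{3/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:square}]
Let $J$ be the least even integer with $16\cdot2^{-J/4}\le\delta$. Replace $f$ by $\max\{f,2^{-J}\}$, which changes $U_{1-\eta}f$ by at most $2^{-J}$. Take $g$ and $k_0$ from Lemma~\ref{lem:L2}, and set
\[
\tau=\frac1{4k_0},\qquad e=(I-U_{1-\tau})^{J/2}g .
\]
This operator multiplies $g^{=\ell}$ by a number between $0$ and $\min\{1,\tau\ell\}^{J/2}$, which is at most $2^{-J}$ for $\ell<k_0$. So Lemma~\ref{lem:L2} gives $\|e\|_2^2\le3\cdot4^{-J}$. Since $0\le g\le1$, we also have $\|e\|_\infty\le2^{J/2}$, and thus $\|e\|_4^4\le3\cdot2^{-J}$.

Expanding the power shows that $g-e=U_{1-\tau}h$ for some $h$ with $\|h\|_\infty\le2^{J/2}$. Apply Lemma~\ref{lem:L4} with
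\[
k=\lceil2J(2/\tau)^{3/2}\rceil=O(\eta^{-3/2}J^7).
\]
We obtain $q\in\Pol_k$ with $\|g-e-q\|_4\le2^{-J}$, and so $\|g-q\|_4\le3\cdot2^{-J/4}$. By Cauchy--Schwarz,
\[
\|g^2-q^2\|_2\le\|g-q\|_4\,\|g+q\|_4\le15\cdot2^{-J/4}.
\]
Together with the initial change of $2^{-J}$, the total error is at most $\delta$.
\end{proof}

\end{document}
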